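\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\xA}{\mathcal{A}}
\newcommand{\xF}{\mathcal{F}}
\newcommand{\xH}{\mathcal{H}}
\newcommand{\xM}{\mathcal{M}}
\newcommand{\xP}{\mathcal{P}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\xR}{\mathbb{R}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bQ}{\bar{Q}}
\newcommand{\bS}{\bar{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\left\langle #1,\,#2\right\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\allowdisplaybreaks

\title{\textbf{Oracle-free collaborative inference\\ from continuously indexed nuisance models}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ju, Chambaz and van der Laan proved that a collaborative estimator built from a continuum of nuisance estimators is asymptotically Gaussian if an oracle index makes a remainder term asymptotically linear and the selected index is close to that oracle. We construct an estimator that needs no oracle, for a class of double-robust parameters that covers the average treatment effect.

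Its inputs are two arbitrary nested families of models, one for each nuisance parameter. We bound its distance to the efficient linear expansion in finite samples. The bound is never worse than the recently established minimax rate for the best pair of models in the families, and can be smaller by a power of the sample size. For models of finite-dimensional type, it is an area under the two curves of approximation error against complexity. For the average treatment effect, this area plus $n^{-1/2}$ is the minimax rate for every pair of curves. The estimator attains it without knowing the curves, or which nuisance parameter is the easier one.

We then start from an arbitrary learning algorithm. If its mean squared error for the propensity score is $o(n^{-1/2}/\log n)$ uniformly over covariate laws, then efficient estimation is possible with no assumption on the regression of the bounded outcome. The power of the logarithm cannot be lowered, and the uniformity over covariate laws cannot be dropped.
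\end{abstract}

\section{Introduction}

The remainder of a double-robust estimator is a product of the errors made on two nuisance parameters, the $Q$- and $G$-components of the law of the data. If one component is estimated poorly, the error on the other enters at first order, and Wald intervals fail. Learning algorithms, however, usually provide a whole path of models indexed by a tuning parameter $h$. How much of the remainder can be removed by using that path?

Ju, Chambaz and van der Laan \cite{JCV} proposed a collaborative targeted minimum loss estimator (C-TMLE) which solves one extra estimating equation, in the direction of the derivative of the path. Their Theorem~1 gives its asymptotic linearity. It assumes that the troublesome part of the remainder is asymptotically linear at some oracle index (their \textbf{A4}), and that the selected index is within $o_P(n^{-1/4})$ of the oracle (their \textbf{A5}). They leave open how to do without \textbf{A4}. We give an estimator that needs neither assumption, and we determine how small the remainder can be made.

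\paragraph{Literature overview.}
Collaborative targeting originates in \cite{vdLG}. Inference that survives the failure of one nuisance estimator is studied in \cite{vdL14,Benkeser,Bonvini,LLC}. These works ask for a rate $o(n^{-1/4})$ together with further conditions on the fitted functions, such as the partial orthogonality of \cite{LLC}. If nothing is known but the accuracy of two fixed fits, the product rate cannot be improved \cite{BKW,JS}. It can be improved in specific models, by undersmoothing \cite{EHL} or by balancing \cite{HW,WS,LWW}. For a regression coefficient in an approximately sparse linear model, the parametric rate is attainable exactly when one of the two approximation exponents exceeds $1/2$ \cite{BCNZ}.

The closest results are those of Gu, Yin, Cai and Fan \cite{GYCF}, Gu \cite{Gu}, and Hu and Simchi-Levi \cite{HS}. They take one generic class for each component, with approximation errors $a_Q,a_G$ and critical radii $s_Q,s_G$. In the partially linear model, the upper bound of \cite{Gu} and the lower bound of \cite{HS} yield the minimax rate
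\begin{equation}\label{eq:known}
n^{-1/2}+a_Qa_G+\min\{a_Gs_Q+s_G^2,\;a_Qs_G+s_Q^2\}.
\end{equation}
The estimator of \cite{Gu}, which is also extended there to the average treatment effect, is tuned with knowledge of these errors. Adaptation over a library of learners, and sharp rates beyond the partially linear model, are listed as open in \cite{HS}.

We address both problems. We also show that choosing the best $h$ in \eqref{eq:known} is not the right goal. Suppose that a class of dimension $k$ approximates $G_0$ within $k^{-\gamma}$, and that nothing is known about $Q_0$. At the best $k$, the nuisance part of \eqref{eq:known} is $o(n^{-1/2})$ only if $\gamma>1$. Using all $k$ together lowers the threshold to $\gamma>1/2$, which is optimal.

Our targeting step adapts an idea of \cite{GYCF,Gu}, with antecedents in \cite{HW,WS}: edit the fitted values as little as possible, subject to moment constraints computed on another subsample. We add constraints at all scales, which are analyzed by chaining; a randomization that lets the two components play symmetric roles; and a rule, in the spirit of Lepski \cite{Lepski}, that decides which component to edit.

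\paragraph{Setting the scene.}
The data are $n\ge3$ independent copies $O_1,\dots,O_n$ of $O\sim P_0$. The observation $O$ includes a covariate $W$ with values in a standard Borel space. We are given three statistics $S,S_Q,S_G$ of $O$ with values in $[0,1]$, and a constant $c\in(0,1]$. The model $\xM$ consists of the laws $P$ such that $E_P(S|W)\ge c$ and
\[
Q(W)\equiv\frac{E_P(S_Q|W)}{E_P(S|W)},\qquad G(W)\equiv\frac{E_P(S_G|W)}{E_P(S|W)}
\]
are at most one. The last requirement is only a normalization, since $S_Q$ and $S_G$ can be multiplied by $c$. The parameter and its canonical gradient are
\[
\Psi(P)\equiv P(SQG),\qquad D^*(P)\equiv\varphi(Q,G)-\Psi(P),\qquad \varphi(Q,G)\equiv S_QG+S_GQ-SQG.
\]
These are double-robust functionals of the type studied in \cite{RLTV}. They cover the two counterfactual means that make up the average treatment effect (Section~\ref{sec:ate}). With $(S,S_Q,S_G)=(1-A,(1-A)Y,cA)$ they cover the effect on the treated, and with $(1,Y,A)$ the expected conditional covariance.

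We identify a function with the vector of its values on the sample. Products of vectors are coordinatewise, $\ip fg\equiv n^{-1}\sum_if_ig_i$, and $\|f\|^2\equiv\ip ff$. We set $\tau_n\equiv\sqrt{\log n/n}$. Unless stated otherwise, $C$ and the constants implicit in $\lesssim$ depend only on $c$. Suprema and selections are assumed measurable.

\paragraph{Organization of the article.}
Section~\ref{sec:general} contains the estimator and the main theorem. Section~\ref{sec:ate} applies the theorem to the average treatment effect and gives the matching lower bound. Section~\ref{sec:algo} treats arbitrary algorithms, and Section~\ref{sec:discuss} discusses limitations. The proofs are in the appendix.

\section{High-level construction and result}\label{sec:general}

\paragraph{Paths and their complexity.}
A \emph{path} is a family $(\xF_h)_{h\in\xH}$, $\xH\subset(0,\infty)$, of nonempty classes of $[0,1]$-valued functions of $W$ that grow as $h$ decreases. It may depend on $n$, on $W_1,\dots,W_n$, and on randomness independent of the data. Let $\xX$ be the $\sigma$-field generated by the covariates and this randomness.

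A \emph{modulus} of a class $\xF$ is a nondecreasing function $\omega$ on $(0,\infty)$ such that $\omega(r)/r$ is nonincreasing with values in $[\tau_n,1]$, and
\[
E_\sigma\sup\{|\ip\sigma d|:d\in\xF-\xF,\ \|d\|\le r\}\le\omega(r)\qquad\text{for all }r\ge1/n.
\]
Here $\sigma$ is a vector of independent random signs. Every class has a smallest modulus, because $\omega(r)=r$ is one and the definition is stable under infima. That modulus is a known function of the covariates, so its use involves no assumption on $P_0$. The \emph{critical radius} is the unique $s\in[\tau_n,1]$ with $\omega(s)=s^2$. It satisfies $\omega(r)\le s(r\vee s)$ for all $r$. We call $\omega$ \emph{linear} if $\omega(r)=sr$. By the maximal inequality for finitely many sub-Gaussian variables,
\begin{equation}\label{eq:finite}
r\mapsto sr\text{ is a modulus of }\xF\text{ whenever }\tau_n\le s\le1\text{ and }\mathrm{card}(\xF)\le e^{ns^2/4}.
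\end{equation}

Consider a path with moduli $\omega_h$ and critical radii $s_h$, used to estimate a function $f_0$. Define
\[
a_h\equiv\frac1n\vee\inf_{f\in\xF_h}\|f-f_0\|,\qquad\rho\equiv\inf_{h\in\xH}(a_h\vee s_h)\in[\tau_n,1].
\]
Thus $\rho$ is the usual rate for estimating $f_0$. For $t>0$, let
\begin{equation}\label{eq:Gamma}
\Gamma(t)\equiv\rho^2+\inf\Big\{\sum_{j=1}^J\omega_{h_j}(r_{j-1})+t\,r_J\Big\},\qquad r_0\equiv\rho,\quad r_j\equiv a_{h_j},
\end{equation}
where the infimum is over all $J\ge0$ and all chains $h_1\ge\dots\ge h_J$ in $\xH$. We are given one path for $Q_0$ and one for $G_0$. Marking the corresponding quantities with subscripts, we set
\[
\Gamma_n\equiv\Gamma_G(\rho_Q)\wedge\Gamma_Q(\rho_G).
\]
The estimator does not use $a_h$, $\rho$ or $\Gamma$. It uses the seminorms $N_Q$ and $N_G$ attached to the two paths by
\[
N(z)\equiv\sup_{h\in\xH}\ \sup_{d\in\xF_h-\xF_h}\frac{|\ip zd|}{\omega_h(\|d\|\vee1/n)},\qquad z\in\xR^n.
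\]

\paragraph{Collaborative construction.}
Set $\lambda\equiv168$ and $\kappa\equiv2(380+380^2/c)$; these values are not optimized. Draw independent labels $B_1,\dots,B_n$ uniformly from $\{1,2,3\}$, and let $I_k\equiv(3\cdot\one\{B_i=k\})_{i\le n}$.
\begin{enumerate}
\item \emph{Initial fits.} Minimize $\ip{I_1}{Sf^2-2S_Qf}+\kappa s_h^2$, to within $1/n$, over all $h$ and all $f\in\xF_h$ in the $Q$-path. Call the result $\hat Q$. Define $\hat G$ likewise from $S_G$ and the $G$-path.

\item \emph{Randomization.} Given the data and labels, draw independent $U_i\in\{0,1,2\}$, equal to $1$ with probability $S(O_i)/2$ and to $2$ with probability $S_G(O_i)/2$. Let $K_i\equiv\one\{U_i\ne0\}$.

\item \emph{Targeting along the whole $G$-path.} Let $\hat u$ be the element of smallest norm of the compact convex set
\begin{equation}\label{eq:feasible}
\Big\{u\in[-1,1]^n:\ N_G\big(2I_3Ku-I_2(S_Q-S\hat Q)\big)\le\lambda\Big\},
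\end{equation}
with $\hat u\equiv0$ if this set is empty. Define
\[
\Delta_Q\equiv2\ip{I_3\big(\one\{U=2\}-\hat G\,\one\{U=1\}\big)}{(1+\hat G)\hat u}.
\]

\item \emph{Targeting along the whole $Q$-path.} Repeat steps 2 and 3 with the letters $Q$ and $G$ exchanged. This gives a vector $\hat v$ and a correction $\Delta_G$.

\item \emph{Selection.} With the convention $0/0=0$, let
\[
T_G\equiv\|\hat v\|+\frac{|\Delta_Q|}{\|\hat u\|},\qquad T_Q\equiv\|\hat u\|+\frac{|\Delta_G|}{\|\hat v\|}.
\]
Set $\Delta\equiv\Delta_Q$ if $T_G\le T_Q$, and $\Delta\equiv\Delta_G$ otherwise. Compute $\langle I_3,\varphi(\hat Q,\hat G)\rangle+\Delta$.
\end{enumerate}
The estimator $\psi_n^*$ is the average of this quantity over the three cyclic permutations of $(I_1,I_2,I_3)$.

\begin{theorem}[Oracle-free expansion]\label{thm:main}
For every $P_0\in\xM$, every pair of paths and every $x\ge1$, with probability at least $1-C(e^{-x}+1/n)$ given $\xX$,
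\[
\big|\psi_n^*-\Psi(P_0)-(P_n-P_0)D^*(P_0)\big|\le C\Big(\Gamma_n+(\rho_Q\vee\rho_G)\sqrt{x/n}\Big).
\]
In particular, if $\Gamma_n=o_P(n^{-1/2})$ and $\rho_Q\vee\rho_G=o_P(1)$, then
\begin{equation}\label{eq:efficient}
\psi_n^*-\Psi(P_0)=(P_n-P_0)D^*(P_0)+o_P(n^{-1/2}).
\end{equation}
\end{theorem}

To make $\Gamma_n$ explicit, define the \emph{profile} of a path as $a(s)\equiv\inf\{a_h:s_h\le s\}$ for $s>0$, with $\inf\emptyset\equiv1$. It is nonincreasing and determines $\rho$:
\begin{equation}\label{eq:rho}
\rho=\inf\{s:a(s)\le s\},\qquad a\ge\rho\ \text{ on }(0,\rho),\qquad a\le\rho\ \text{ on }(\rho,\infty).
\end{equation}
The \emph{area} associated with two profiles is
\begin{equation}\label{eq:area}
\xA(a_Q,a_G)\equiv\int_0^{\rho_Q\vee\rho_G}\min\{s,\,a_Q(s),\,a_G(s)\}\,ds.
\end{equation}
It is nondecreasing in each profile.

\begin{lemma}[Size of the remainder]\label{lem:size}
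(i) For all paths,
\[
\Gamma_n\le2\min\Big\{\inf_h\big(s_{G,h}^2+a_{G,h}\,\rho_Q\big),\ \inf_h\big(s_{Q,h}^2+a_{Q,h}\,\rho_G\big)\Big\}.
\]
(ii) If the moduli are linear, then $\Gamma_n\le22\,\xA(a_Q,a_G)$.
\end{lemma}

At a fixed $P_0$, the condition $\rho_Q\vee\rho_G=o_P(1)$ can always be arranged. Let $e_1,e_2,\dots$ enumerate the simple functions with rational values in $[0,1]$ built on a countable algebra that generates the $\sigma$-field of $W$. For every law $\nu$, they are dense in $L^2(\nu)$ among the $[0,1]$-valued functions. To \emph{complete} a path, add $e_1,\dots,e_n$ to each of its classes, and insert $\{e_1,\dots,e_n\}$ as its smallest class.

\begin{lemma}[Completion]\label{lem:complete}
Complete both paths and use their smallest moduli. Then $\Gamma_n$ is multiplied by at most a universal constant, and $\rho_Q\vee\rho_G=o_P(1)$ under every $P_0\in\xM$.
\end{lemma}

\paragraph{Commenting on the result.}
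The C-TMLE of \cite{JCV} solves one equation along the tangent to the path. Constraint \eqref{eq:feasible} asks instead for an approximate equation along every chord of every class, with a tolerance equal to the noise level of that chord. No differentiability in $h$ is needed, and no undersmoothed index is ever selected.

Since $\rho\le a_h+s_h$ for every $h$, Lemma~\ref{lem:size}(i) shows that $\psi_n^*$ attains \eqref{eq:known}, with errors and radii measured on the observed covariates, for all pairs of classes at once. Part (ii) goes further. Take profiles $1\wedge(s/\tau_n)^{-2\gamma_1}$ and $1\wedge(s/\tau_n)^{-2\gamma_2}$, in either order, with $\gamma_1\ge\gamma_2>0$. They correspond to approximation errors $k^{-\gamma_1}$ and $k^{-\gamma_2}$ in dimension $k$. Integration gives
\[
\xA\asymp\Big(\frac{\log n}{n}\Big)^{2\gamma_1/(2\gamma_1+1)}\ \text{ if }\gamma_1>\tfrac12,\qquad
\xA\asymp\Big(\frac{\log n}{n}\Big)^{(\gamma_1+\gamma_2)/(2\gamma_2+1)}\ \text{ if }\gamma_1<\tfrac12.
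\]
The first rate is $o(n^{-1/2})$ and the second is not $O(n^{-1/2})$. So the threshold found in \cite{BCNZ} for sparse linear models does not depend on linearity or sparsity.

Under the conditions of \eqref{eq:efficient}, the average of $\langle I_3,(\varphi(\hat Q,\hat G)-\psi_n^*)^2\rangle$ over the three permutations converges in probability to $P_0D^*(P_0)^2$. Indeed, $\varphi$ is Lipschitz and the initial fits are consistent (Lemma~\ref{lem:pilot}). Wald intervals are therefore asymptotically exact when this variance is positive.

\section{Inferring the average treatment effect: efficiency and optimality}\label{sec:ate}

\subsection{Preliminary}

Let $O=(W,A,Y)$ with $A\in\{0,1\}$ and $Y\in[0,1]$. Write $\bQ(A,W)\equiv E_P(Y|A,W)$ and $\pi(W)\equiv P(A=1|W)$, and assume that $c\le\pi\le1-c$. The average treatment effect and its efficient influence curve are
\begin{align*}
\Theta(P)&\equiv E_P\big(\bQ(1,W)-\bQ(0,W)\big),\\
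D^*_\Theta(P)&\equiv\Big(\frac A\pi-\frac{1-A}{1-\pi}\Big)(Y-\bQ(A,W))+\bQ(1,W)-\bQ(0,W)-\Theta(P).
\end{align*}
For the treated arm, take $(S,S_Q,S_G)=(A,AY,c)$. Then $Q=\bQ(1,\cdot)$, $G=c/\pi$ and $\Psi(P)=cE_P\bQ(1,W)$. For the control arm, replace $A$ with $1-A$. Let $\theta_n^*$ be the difference of the two estimators $\psi_n^*$, divided by $c$. If \eqref{eq:efficient} holds in both arms, then
\begin{equation}\label{eq:ate}
\theta_n^*-\Theta(P_0)=(P_n-P_0)D^*_\Theta(P_0)+o_P(n^{-1/2}).
\end{equation}

\subsection{Asymptotics}

Here are two conditions on a component $f_0$ and its path.
\begin{description}
\item[D1] For every $n$, the path contains the same $P_0$-Donsker class, whose closure in $L^2(P_0)$ contains~$f_0$.
\item[D2] There are $L>0$ and $\gamma>1/2$ such that, for every $n$, the path contains deterministic classes $\xF^1\subset\dots\subset\xF^n$ with the following properties. The class $\xF^k$ has an $n^{-2}$-net in supremum norm of cardinality at most $n^k$, and its $L^2(P_0)$-distance to $f_0$ is at most $Lk^{-\gamma}$.
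\end{description}

\begin{corollary}[One good path suffices]\label{cor:ate}
Suppose that, in each arm, at least one of the two components satisfies \textbf{D1} or \textbf{D2}. If $\theta_n^*$ is built from the completed paths and their smallest moduli, then \eqref{eq:ate} holds.
\end{corollary}

Compare this with the corollary of \cite{JCV} on the average treatment effect. Its assumptions \textbf{C1}, \textbf{C2} and \textbf{C4} make $\pi_0$ an $L^2(P_0)$-limit of members of a Donsker class of functions bounded away from zero and one. The images of that class under the Lipschitz maps $\pi\mapsto c/\pi$ and $\pi\mapsto c/(1-\pi)$ are Donsker too. If the statistician includes them in the $G$-paths, then \textbf{D1} holds. The oracle, the smoothness in $h$, the rate conditions and the conditions on the estimator of $\bQ_0$ are then all unnecessary. Moreover, the influence curve is the efficient one, with no unknown additional term.

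\subsection{A matching lower bound}

Call $\alpha:(0,\infty)\to[1/n,1]$ \emph{admissible} if it is nonincreasing and equals one on $(0,\tau_n)$. Every profile is admissible. For admissible functions, define $\rho$ and $\xA$ by \eqref{eq:rho} and \eqref{eq:area}.

\begin{theorem}[The area is the minimax rate]\label{thm:lower}
Let $c=1/4$. There are universal constants $n_0$ and $C$ with the following property. For all $n\ge n_0$ and all admissible $\alpha_Q,\alpha_G$, there exist deterministic paths with linear moduli, and a finite set $\xP$ of laws with $W$ uniform on $[0,1]$, such that:
\begin{enumerate}
\item[(i)] under every $P\in\xP$, in both arms and for all values of the covariates, $a_Q\le\alpha_Q$ and $a_G\le\alpha_G$;
\item[(ii)] every estimator $\hat\theta$, possibly randomized, satisfies
\[
\max_{P\in\xP}P\Big(|\hat\theta-\Theta(P)|\ge C^{-1}\big(n^{-1/2}+\xA(\alpha_Q,\alpha_G)\big)\Big)\ge\frac13.
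\]
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:main} and Lemma~\ref{lem:size}(ii), $\theta_n^*$ attains this rate for all paths with linear moduli that satisfy (i). Adaptation to the two profiles thus costs only a constant factor. The proof hides perturbations in a large orthogonal dictionary, as in \cite{HS}, but does so at all scales simultaneously so that their effects add up.

\section{Inferring the average treatment effect: arbitrary algorithms}\label{sec:algo}

The nuisance estimators of \cite{JCV} are algorithms, which need not come with a class of functions. It is natural to hope that any algorithm with mean squared error $o(n^{-1/2})$ for one component would be enough for root-$n$ inference. The next theorem shows that this is false by a logarithmic factor.

An \emph{algorithm} $\bbA$ maps each finite sequence of covariates with binary labels to a function with values in $[c,1-c]$. Any tuning of $h$ is part of $\bbA$. Let $\hat f_m$ be its output on $m$ independent pairs, in which the covariate $w$ has law $\nu$ and the label is Bernoulli with parameter $f(w)$. Set
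\[
R_m(f,\nu)\equiv E\int(\hat f_m-f)^2\,d\nu,\qquad R_m(f)\equiv\sup_\nu R_m(f,\nu),
\]
where the supremum is over finitely supported laws.

We build paths by training $\bbA$ on its own predictions, as in predictive resampling \cite{FHW}. Start from the empty sample. At each step, draw $w$ uniformly from $W_1,\dots,W_n$, draw a Bernoulli label whose parameter is the current fit at $w$, append the pair, and refit. Let $\Pi_m$ be the law of the fit after $m$ steps. Draw an independent sequence of functions from $\Pi\equiv n^{-2}\sum_{m=1}^{n^2}\Pi_m$.

For $s\in[3\tau_n,1]$, the class of index $h=1/s$ in the $Q$-paths consists of $e_1,\dots,e_n$ and the first $\lfloor e^{ns^2/4}/2\rfloor$ draws. For the $G$-paths, each draw $f$ is replaced with $c/f$ or $c/(1-f)$, according to the arm. By \eqref{eq:finite}, these classes have the modulus $r\mapsto sr$. Let $\theta_n^*$ be the resulting estimator, defined as soon as $3\tau_n\le1$.

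\begin{theorem}[The threshold for arbitrary algorithms]\label{thm:algo}
\leavevmode
\begin{enumerate}
\item[(i)] Let $\bbA$ be any algorithm. Suppose that
\[
R_m(f)=o\big(m^{-1/2}/\log m\big)
\]
either for $f=\pi_0$, or for both $f=\bQ_0(0,\cdot)$ and $f=\bQ_0(1,\cdot)$. Then \eqref{eq:ate} holds. If the condition is weakened to $R_m(f)\le Lm^{-1/2}/\log m$ for all $m\ge2$, then $\theta_n^*-\Theta(P_0)=O_P(n^{-1/2})$, uniformly over such $P_0$.

\item[(ii)] Let $c=1/4$ and $0\le\zeta<1$. For all large $n$, there are an algorithm and a set $\xP$ of laws such that $R_m(\pi)\le Cm^{-1/2}(\log m)^{-\zeta}$ for all $m\ge2$ and $P\in\xP$, while every estimator satisfies
\[
\max_{P\in\xP}P\big(|\hat\theta-\Theta(P)|\ge C^{-1}n^{-1/2}(\log n)^{1-\zeta}\big)\ge1/3.
\]

\item[(iii)] Let $c=1/4$ and $0<\beta<1/2$, and write $P_W$ for the law of $W$ under $P$. For all large $n$, there are an algorithm and a set $\xP$ of laws such that $R_m(\pi,P_W)\le m^{-2\beta}$ for all $m\ge1$ and $P\in\xP$, while every estimator satisfies
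\[
\max_{P\in\xP}P\big(|\hat\theta-\Theta(P)|\ge C^{-1}n^{-\beta}\big)\ge1/4.
\]
\end{enumerate}
\end{theorem}

Part (i) involves no Donsker, smoothness or orthogonality condition, and requires the algorithm to perform well only at the true function. It does not conflict with \cite{BKW,JS}, because it uses the guarantee at sample sizes up to $n^2$. Part (iii) shows that a guarantee under the true covariate law alone gives nothing beyond the product rate. This explains why the rate conditions of \cite{JCV} had to be supplemented.

\section{Discussion}\label{sec:discuss}

Targeting along an entire path removes the need for an oracle tuning parameter. For the average treatment effect, it attains the minimax rate for every pair of approximation profiles.

The results have several limitations. Our parameters are those of the form $P(SQG)$. They include the only example treated in \cite{JCV}, but not every parameter that fits its abstract framework. Our estimator is a corrected one-step estimator rather than a substitution estimator, and we make no claim about the LASSO-C-TMLE itself.

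The lower bounds are minimax statements. Theorem~\ref{thm:lower} concerns the least favorable paths with given profiles, and special paths such as linear sieves can allow faster rates. When nothing is assumed about one component, the root-$n$ bound is uniform, but the efficient expansion obtained through Lemma~\ref{lem:complete} is pointwise in $P_0$.

Finally, our results concern statistical possibility. Program \eqref{eq:feasible} is convex, but evaluating its constraint can be hard, and Section~\ref{sec:algo} uses exponentially many draws. We have no computationally efficient version for general paths.

\appendix
\section{Proofs}

\subsection{Three lemmas}

Throughout this subsection and the next, we work conditionally on $\xX$. We write $\bS\equiv E_{P_0}(S|W)\ge c$.

We use the following classical facts. Let $\xi$ have independent centered coordinates in $[-b,b]$, let $T\subset[-1,1]^n$ satisfy $\sup_T\|d\|\le r$, and put $Z\equiv\sup_T|\ip\xi d|$. Symmetrization and contraction \cite[Lemma~6.3, Theorems~4.4 and~4.12]{LT} give
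\begin{equation}\label{eq:contraction}
EZ\le2b\,E\sup_T|\ip\sigma d|,\qquad E\sup_T|\langle\sigma,d^2\rangle|\le4E\sup_T|\ip\sigma d|.
\end{equation}
Since $Z$ is a convex, $(r/\sqrt n)$-Lipschitz function of $\xi$, \cite[Theorem~6.10]{BLM} gives
\begin{equation}\label{eq:concentration}
P\big(Z>EZ+2br\sqrt{2x/n}\big)\le e^{-x}\qquad(x>0).
\end{equation}
Finally, if $|\xi_i|\le|y_i|$ for a fixed vector $y$, then Hoeffding's inequality gives $|\ip\xi1|\le\|y\|\sqrt{2x/n}$ with probability at least $1-2e^{-x}$.

\begin{lemma}\label{lem:noise}
For any path and $\xi$ as above, with probability at least $1-C/n$, we have $N(\xi)\le28b$ and
\[
|\langle\xi,d^2\rangle|\le52b\,\omega_h(\|d\|\vee1/n)\qquad\text{for all }h\in\xH\text{ and }d\in\xF_h-\xF_h.
\]
\end{lemma}

\begin{proof}
Let $r\in[1/n,1]$ and $w\in[n^{-2},1]$ be powers of two. Let $T(r,w)$ be the union of the sets $\{d\in\xF_h-\xF_h:\|d\|\le r\}$ over all $h$ with $\omega_h(r)\le w$, and discard the pairs for which there is no such $h$. For the remaining pairs, $r\tau_n\le w$. The union is nested and $\sigma$ takes finitely many values, so $E\sup_{T(r,w)}|\ip\sigma d|\le w$.

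Apply \eqref{eq:contraction} and \eqref{eq:concentration} with $x=3\log n$ to $T(r,w)$ and to $\{d^2:d\in T(r,w)\}$. With probability at least $1-2n^{-3}$,
\[
\sup_{T(r,w)}|\ip\xi d|\le7bw,\qquad\sup_{T(r,w)}|\langle\xi,d^2\rangle|\le13bw.
\]
Take a union bound over the $O(\log^2n)$ pairs. Given $h$ and $d$, round $\|d\|\vee1/n$ up to a power of two $r$, and round $\omega_h(r)$ up to a power of two $w$. Then $d\in T(r,w)$ and $w\le4\omega_h(\|d\|\vee1/n)$.
\end{proof}

The next lemma is the usual oracle inequality for penalized least squares.

\begin{lemma}\label{lem:pilot}
Let $\hat h$ be the index selected with $\hat Q$ in step 1. With probability at least $1-C/n$, we have $\|\hat Q-Q_0\|\vee s_{\hat h}\lesssim\rho_Q$. The same holds for $G$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_Q$. Choose $h^*$ and $f^*\in\xF_{h^*}$ with $s_{h^*}\le2\rho$ and $\|f^*-Q_0\|\le4\rho$. Let $d\equiv\hat Q-f^*$ and $s\equiv s_{\hat h}\vee s_{h^*}$. By the definition of $\hat Q$,
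\[
\langle I_1S,d^2\rangle+2\ip{I_1(Sf^*-S_Q)}d\le\kappa s_{h^*}^2-\kappa s_{\hat h}^2+1/n.
\]
The vectors $I_1S$ and $I_1(Sf^*-S_Q)$ have independent coordinates, with means $\bS$ and $\bS(f^*-Q_0)$. After centering, they are bounded by $3$ and $4$. Both $\hat Q$ and $f^*$ lie in the larger of $\xF_{\hat h}$ and $\xF_{h^*}$, whose modulus at $\|d\|\vee1/n$ is at most $s(\|d\|+s)$. By Lemma~\ref{lem:noise}, with probability at least $1-C/n$ the left-hand side is at least
\[
c\|d\|^2-8\rho\|d\|-380s(\|d\|+s)\ \ge\ \frac c2\|d\|^2-\frac{64}c\rho^2-\frac\kappa2s^2.
\]
Since $s^2\le s_{\hat h}^2+s_{h^*}^2$ and $1/n\le\rho^2$, we obtain $c\|d\|^2+\kappa s_{\hat h}^2\lesssim\rho^2$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $L\ge2$ and $t>0$. Suppose that $\hat f\in\xF_{\hat h}$, that $\|\hat f-f_0\|\vee s_{\hat h}\le L\rho$, and that $z\in\xR^n$ satisfies $N(z)\le L$ and $\|z\|\le Lt$. Then $|\langle z,f_0-\hat f\rangle|\le2L^3\,\Gamma(t)$.
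\end{lemma}

\begin{proof}
Fix a chain as in \eqref{eq:Gamma}. If $r_J\ge\rho$, the Cauchy--Schwarz inequality gives the bound $L^2tr_J$. Otherwise, let $i\ge1$ be the first index with $r_i<\rho$. For $j\ge i$, choose $f_j\in\xF_{h_j}$ with $\|f_j-f_0\|\le2r_j$, and write
\[
f_0-\hat f=(f_i-\hat f)+\sum_{j=i+1}^J(f_j-f_{j-1})+(f_0-f_J).
\]
Both $f_i$ and $\hat f$ lie in the larger of $\xF_{h_i}$ and $\xF_{\hat h}$, and $\|f_i-\hat f\|\le2L\rho$. As $\rho\le r_{i-1}$,
\[
|\langle z,f_i-\hat f\rangle|\le L\omega_{\hat h}(2L\rho)+L\omega_{h_i}(2L\rho)\le2L^3\rho^2+2L^2\omega_{h_i}(r_{i-1}).
\]
For $j>i$, the increment $f_j-f_{j-1}$ lies in $\xF_{h_j}-\xF_{h_j}$ and has norm at most $4r_{j-1}$. It contributes at most $4L\omega_{h_j}(r_{j-1})$. The last term contributes at most $2Ltr_J$, by the Cauchy--Schwarz inequality. Add these bounds and take the infimum over chains.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

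We have $(I_1+I_2+I_3)/3=1$ and $P_n\varphi(Q_0,G_0)=\Psi(P_0)+(P_n-P_0)D^*(P_0)$. It therefore suffices to bound $|M+\Delta|$ for one permutation, where
\[
M\equiv\langle I_3,\varphi(\hat Q,\hat G)-\varphi(Q_0,G_0)\rangle.
\]
Below we intersect a bounded number of events, each of probability at least $1-C(e^{-x}+1/n)$. Set
\[
u_0\equiv Q_0-\hat Q,\qquad v_0\equiv G_0-\hat G,\qquad u^*\equiv u_0/(1+G_0)\in[-1,1]^n.
\]
By Lemma~\ref{lem:pilot}, $\|u_0\|\lesssim\rho_Q$ and $\|v_0\|\lesssim\rho_G$.

\medskip\noindent\emph{Step one: $u^*$ is feasible.}
Condition on the set $\{i:B_i=1\}$ and on the observations in it. This fixes $\hat Q$, $\hat G$ and $u^*$. The other labels are independent and uniform on $\{2,3\}$, and they are independent of the pairs $(O_i,U_i)$. For those indices,
\begin{equation}\label{eq:means}
E(2K_iu_i^*)=\bS_i(1+G_{0,i})u_i^*=\bS_iu_{0,i}=E\big(S_{Q,i}-S_i\hat Q_i\big).
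\end{equation}
Hence $2I_3Ku^*-I_2(S_Q-S\hat Q)$ has independent centered coordinates bounded by $6$. By Lemma~\ref{lem:noise} and the choice $\lambda=28\times6$, the vector $u^*$ belongs to \eqref{eq:feasible} with probability at least $1-C/n$. On that event, with $z\equiv2I_3K(\hat u-u^*)$,
\begin{equation}\label{eq:z}
\|\hat u\|\le\|u^*\|\lesssim\rho_Q,\qquad\|z\|\lesssim\rho_Q,\qquad N_G(z)\le2\lambda.
\end{equation}

\medskip\noindent\emph{Step two: the effect of one correction.}
Expanding $\varphi$ gives $M=Z_1-2\ip{I_3Ku^*}{v_0}$, where
\[
Z_1\equiv\ip{I_3}{-(S_Q-SQ_0)v_0-(S_G-SG_0)u_0+(2Ku^*-Su_0)v_0}.
\]
Given all labels and the observations with label 1, the summands of $Z_1$ are independent. They are centered, by the definitions of $Q_0,G_0$ and by \eqref{eq:means}, and bounded by $12(|u_{0,i}|+|v_{0,i}|)$. Hoeffding's inequality gives $|Z_1|\lesssim(\rho_Q\vee\rho_G)\sqrt{x/n}$.

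Now condition on all labels, on the observations with labels 1 and 2, and on the $K_i$ with $B_i=3$. This fixes $\hat u$. The variables $U_i$ with $B_i=3$ and $K_i=1$ remain independent. Each equals $2$ with probability $G_{0,i}/(1+G_{0,i})$, and $1$ otherwise. The conditional mean of $\one\{U_i=2\}-\hat G_i\one\{U_i=1\}$ is therefore $K_iv_{0,i}/(1+G_{0,i})$ when $B_i=3$. Consequently,
\begin{equation}\label{eq:Delta}
\Delta_Q=Z_2+2\ip{I_3K\hat u}{v_0\,\frac{1+\hat G}{1+G_0}},
\end{equation}
where $Z_2$ is an average of conditionally independent centered terms bounded by $24|\hat u_i|$. Two applications of Hoeffding's inequality give
\begin{equation}\label{eq:Z2}
|Z_2|\lesssim\|\hat u\|\big(\sqrt{x/n}\wedge\tau_n\big).
\end{equation}
Since $1+\hat G=1+G_0-v_0$, we reach the identity
\[
M+\Delta_Q=Z_1+Z_2+\ip z{v_0}-2\ip{I_3K\hat u}{\frac{v_0^2}{1+G_0}}.
\]
The last term is at most $6\|v_0\|^2\lesssim\rho_G^2$ in absolute value. By \eqref{eq:z} and Lemmas~\ref{lem:pilot} and~\ref{lem:chain}, $|\ip z{v_0}|\lesssim\Gamma_G(\rho_Q)$. Thus
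\begin{equation}\label{eq:branch}
|M+\Delta_Q|\lesssim\Gamma_G(\rho_Q)+(\rho_Q\vee\rho_G)\sqrt{x/n}.
\end{equation}
By symmetry, \eqref{eq:z}--\eqref{eq:branch} have counterparts in which $Q$ and $G$ are exchanged and $\hat v$ replaces $\hat u$.

\medskip\noindent\emph{Step three: a wrong selection is harmless.}
By \eqref{eq:Delta} and \eqref{eq:Z2}, $|\Delta_Q|\lesssim\|\hat u\|(\tau_n+\|v_0\|)\lesssim\|\hat u\|\rho_G$. Together with $\|\hat v\|\lesssim\rho_G$, this gives $T_G\lesssim\rho_G$. Likewise, $T_Q\lesssim\rho_Q$. The definitions of $T_Q$ and $T_G$ also give
\[
|\Delta_Q|\vee|\Delta_G|\le T_QT_G.
\]
Suppose that $\rho_G\le\rho_Q$. Either $\Delta=\Delta_Q$, or else $T_Q\le T_G$ and
\[
|\Delta-\Delta_Q|\le2T_G^2\lesssim\rho_G^2\le\Gamma_G(\rho_Q).
\]
So \eqref{eq:branch} holds with $\Delta$ in place of $\Delta_Q$. Taking $J=0$ in \eqref{eq:Gamma} shows that $\Gamma_G(\rho_Q)\le2\rho_Q^2\le2\Gamma_Q(\rho_G)$, whence $\Gamma_G(\rho_Q)\le2\Gamma_n$. The case $\rho_Q\le\rho_G$ is symmetric. This proves the inequality, and \eqref{eq:efficient} follows since $x$ is arbitrary. \qed

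\subsection{Proof of Lemma~\ref{lem:size}}

(i) Taking $J=0$ for the path with the smaller $\rho$ gives $\Gamma_n\le2\rho_Q\rho_G$. Fix $h$ in the $G$-path. If $\rho_G\le a_h$, it follows that $\Gamma_n\le2a_h\rho_Q$. Otherwise $\rho_G\le s_h$, and the chain reduced to $h$ gives $\Gamma_G(\rho_Q)\le2s_h^2+a_h\rho_Q$. The $Q$-path is treated in the same way.

(ii) By symmetry, assume that $\rho\equiv\rho_G\le t\equiv\rho_Q$. Write $a=a_G$ and $\underline a(s)\equiv s\wedge a(s)$. By \eqref{eq:rho}, $\xA=\int_0^t\underline a\ge\rho^2/2$.

Let $t_j\equiv2^j\rho$, and let $J$ be the smallest positive integer with $t_J\ge t$. For $1\le j\le J$, choose $h_j$ with $s_{h_j}\le t_j$ and $a_{h_j}\le2a(t_j)$. Replacing $h_j$ with $\min_{i\le j}h_i$ preserves both properties and produces a chain. Hence
\[
\Gamma_G(t)\le3\rho^2+2\sum_{j=2}^Jt_j\,a(t_{j-1})+2t\,a(t_J).
\]
By \eqref{eq:rho}, $a(t_j)\le\rho$ for $j\ge1$. For $2\le j\le J$, we thus have $\underline a\ge a(t_{j-1})$ on $[t_{j-2},t_{j-1}]$, a subinterval of $[0,t]$ of length $t_j/4$. Similarly, $\underline a\ge a(t_J)/2$ on $[t/2,t]$. The three terms are therefore at most $6\xA$, $8\xA$ and $8\xA$. \qed

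\subsection{Proof of Lemma~\ref{lem:complete}}

Let $\xF$ have modulus $\omega$, and let $r\ge1/n$. For $k\le n$, set $Z_k\equiv\sup\{|\ip\sigma{f-e_k}|:f\in\xF,\ \|f-e_k\|\le r\}$, with $\sup\emptyset\equiv0$. Fixing one such $f'$ and writing $f-e_k=(f-f')+(f'-e_k)$ shows that
\[
EZ_k\le\omega(2r)+r/\sqrt n\le3\omega(r).
\]
By \eqref{eq:concentration} and a union bound, $E\max_kZ_k\lesssim\omega(r)+r\tau_n\lesssim\omega(r)$. The differences $e_k-e_l$ contribute at most $2r\tau_n$. So $r\wedge C\omega(r)$ is a modulus of the enlarged class, for a universal $C$.

It follows that critical radii and $\rho$ grow by at most a constant factor, while approximation errors do not grow. Using the same chains in \eqref{eq:Gamma}, and $\omega(Cr)\le C\omega(r)$, proves the first claim.

By \eqref{eq:finite}, the class $\{e_1,\dots,e_n\}$ has critical radius at most $2\tau_n$. For each $\varepsilon>0$, some fixed $e_k$ satisfies $P_0(e_k-f_0)^2<\varepsilon^2$. The law of large numbers then gives $P(\rho>\varepsilon)\to0$. \qed

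\subsection{Proof of Corollary~\ref{cor:ate}}

The quantity $\Gamma(t)$ is nondecreasing in $t$ and in the moduli. By Theorem~\ref{thm:main} and Lemma~\ref{lem:complete}, it suffices to show that $\Gamma_n=o_P(n^{-1/2})$ before completion, for some choice of moduli.

Under \textbf{D1}, let $\xF$ be the Donsker class and define
\[
\phi_n(r)\equiv\sqrt n\,E_\sigma\sup\{|\ip\sigma d|:d\in\xF-\xF,\ \|d\|\le r\}.
\]
For a uniformly bounded Donsker class, $\sqrt n\,E\sup|\ip\sigma d|$ is bounded when the supremum is over $\xF-\xF$. It tends to zero when the supremum is restricted to $P_0d^2\le\delta_n$, for any $\delta_n\to0$ \cite[Section~2.3]{vdVW}. Moreover, $\sup_d|(P_n-P_0)d^2|=o_P(1)$ \cite[Section~2.10]{vdVW}. Hence $\phi_n(1)=O_P(1)$ and $\phi_n(n^{-1/8})=o_P(1)$. The function
\[
\omega(r)\equiv r\wedge\Big[n^{-1/2}\phi_n(n^{-1/8})+\big(\tau_n+n^{-3/8}\phi_n(1)\big)r\Big]
\]
is a modulus of $\xF$, and its critical radius is $o_P(n^{-1/4})$. Some sequence in $\xF$ converges to $f_0$ almost everywhere, so the approximation error is almost surely $1/n$. Lemma~\ref{lem:size}(i) concludes.

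Under \textbf{D2}, constants may depend on $L$ and $\gamma$. Passing to the net shows that $\xF^k$ has the linear modulus of slope $1\wedge6\tau_n\sqrt k$. Let $k_0\equiv\lceil\tau_n^{-2/(2\gamma+1)}\rceil$ and $k_j\equiv2^jk_0$, and let $J$ be the largest integer with $k_J\le n$. The class $\xF^{k_0}$ gives $E\rho^2\lesssim k_0^{-2\gamma}$. Along the chain $\xF^{k_1},\dots,\xF^{k_J}$, Jensen's inequality gives $Er_j\lesssim k_j^{-\gamma}+1/n$. As $\gamma>1/2$,
\[
E\Gamma_n\le E\Gamma(1)\lesssim k_0^{-2\gamma}+\tau_n\sum_{j=1}^Jk_j^{1/2-\gamma}+\frac{\log n}n+n^{-\gamma}\lesssim\tau_n^{4\gamma/(2\gamma+1)},
\]
which is $o(n^{-1/2})$. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

We use Le Cam's bound in the following form. Suppose that $\Theta$ is constant on each of two finite sets of laws, and that the two values differ by $2\eta$. Suppose also that two mixtures of the corresponding $n$-sample laws are at total variation distance $v$. Then every estimator errs by at least $\eta$ with probability at least $(1-v)/2$ under one of the laws. Recall that $v\le\sqrt{\chi^2}/2$.

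\medskip\noindent\emph{Step one: the amplitudes.}
Let $\varepsilon\equiv1/30$, and let $\rho_Q,\rho_G$ be associated with $\alpha_Q,\alpha_G$. Assume first that $\rho_G\le t\equiv\rho_Q$. Choose $J\ge0$ so that the numbers $t_j\equiv2^{j-J}t$, $0\le j\le J$, satisfy $\tau_n\le t_0<2\tau_n$. Define
\[
\mu_j\equiv\alpha_G(t_j)\wedge\rho_G,\quad\mu_{J+1}\equiv0,\qquad b_j\equiv\varepsilon(\mu_j-\mu_{j+1}),\qquad b_j'\equiv\varepsilon t_j.
\]
If $j<J$ and $t_{j+1}<\rho_G$, then $b_j=0$ by \eqref{eq:rho}. In all other cases, $b_j\le\varepsilon\rho_G\le2\varepsilon t_j$. Using also that $\alpha_Q\ge t$ on $(0,t)$, we get, for all $s>0$,
\begin{equation}\label{eq:amplitudes}
d_j\equiv b_j+b_j'\le3\varepsilon t_j,\qquad\sum_{j:t_j>s}b_j\le2\varepsilon\alpha_G(s),\qquad\sum_{j:t_j>s}b_j'\le2\varepsilon\alpha_Q(s).
\end{equation}
The integrand of \eqref{eq:area} is at most $\mu_j$ on $[t_j,t_{j+1}]$, so $\xA\le2\tau_n^2+\sum_jt_j\mu_j$. Summation by parts then gives
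\begin{equation}\label{eq:Lambda}
\Lambda\equiv\sum_jb_jb_j'\ge\frac{\varepsilon^2}2\sum_jt_j\mu_j\ge\frac{\varepsilon^2}2\big(\xA-2\tau_n^2\big).
\end{equation}
If $\rho_Q<\rho_G$, exchange $(Q,b')$ with $(G,b)$. Then \eqref{eq:amplitudes} and the lower bound on $\Lambda$ still hold.

\medskip\noindent\emph{Step two: the laws.}
Let $p_j\equiv\lfloor e^{nt_j^2/8}\rfloor$, which is at least $2$ for large $n$. Use distinct binary digits of $W$ to define independent random signs $\phi_{j,l}(W)$, for $0\le j\le J$ and $1\le l\le p_j$. For $k=(k_0,\dots,k_J)$ with $1\le k_j\le p_j$, set
\[
g_k\equiv\sum_jb_j\phi_{j,k_j},\qquad q_k\equiv\sum_jb_j'\phi_{j,k_j}.
\]
Both are bounded by $2\varepsilon$. Under all our laws, $Y$ is binary and $\bQ(0,\cdot)=1/2$. Define
\[
P_k:\ \pi=\frac{1+g_k}2,\ \ \bQ(1,\cdot)=\frac{1+q_k}2;\qquad\quad P_*:\ \pi=\frac12,\ \ \bQ(1,\cdot)=\frac{1+\Lambda}2.
\]
Let $P_{**}$ be defined like $P_*$, with $\Lambda+\varepsilon n^{-1/2}$ in place of $\Lambda$. Let $\xP$ consist of all these laws. Note that $\Theta(P_k)=0$ and $\Theta(P_*)=\Lambda/2$.

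\medskip\noindent\emph{Step three: the paths.}
Fix an arm and a component. For $s\in[\tau_n,1]$, the class of index $1/s$ contains that component of $P_*$ and of $P_{**}$. It also contains, for all $k$ and all $s'\le s$, the component obtained from $P_k$ by deleting the terms with $t_j>s'$ from $g_k$ and $q_k$. These classes are nested. For large $n$, their cardinality is at most
\[
3+2\prod_{j:t_j\le s}p_j\le3+2e^{ns^2/6}\le e^{ns^2/4},
\]
so they have the modulus $r\mapsto sr$ by \eqref{eq:finite}. The components $(1+q_k)/2$ and $1/(2\pm2g_k)$ are $1$-Lipschitz functions of $q_k$ and $g_k$ on $[-2\varepsilon,2\varepsilon]$. By \eqref{eq:amplitudes}, they are approximated in supremum norm within $\alpha_Q(s)$ and $\alpha_G(s)$. This proves (i).

\medskip\noindent\emph{Step four: the divergence.}
Let $L_k\equiv dP_k/dP_*$ and $Y'\equiv2Y-1$. Then
\[
L_k-1=-(1-A)g_k+A\,\frac{g_k+Y'(q_k+g_kq_k-\Lambda)}{1+Y'\Lambda}.
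\]
The diagonal terms of $g_kq_k$ sum to $\Lambda$, and $\Lambda\le1/2$. Therefore
\[
L_k-1=\sum_j\eta_j\,\phi_{j,k_j}+\sum_{i<j}\eta_{ij}\,\phi_{i,k_i}\phi_{j,k_j},
\]
where $\eta_j$ and $\eta_{ij}$ are functions of $(A,Y)$ that do not depend on $k$, with $|\eta_j|\le2d_j$ and $|\eta_{ij}|\le2d_id_j$.

Under $P_*$, the pair $(A,Y)$ is independent of $W$, and distinct products of signs are orthonormal. With $\Sigma\equiv\sum_{j:k_j=k_j'}d_j^2\le1$, it follows that
\[
P_*(L_kL_{k'})\le1+4\Sigma+2\Sigma^2\le e^{6\Sigma}.
\]
Raise this to the power $n$ and average over independent uniform $k$ and $k'$. By \eqref{eq:amplitudes}, $6d_j^2\le t_j^2/16$. So the $\chi^2$-divergence of the uniform mixture of the $P_k^{\otimes n}$ from $P_*^{\otimes n}$ satisfies
\[
1+\chi^2\le\prod_j\big(1+p_j^{-1}e^{6nd_j^2}\big)\le\exp\Big(2\sum_je^{-nt_j^2/16}\Big)\le\exp\Big(2\sum_{j\ge0}n^{-4^j/16}\Big).
\]
For $n\ge n_0$, the total variation distance is thus at most $1/3$. Le Cam's bound gives an error of at least $\Lambda/4$ with probability at least $1/3$.

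Finally, $\chi^2(P_{**}^{\otimes n},P_*^{\otimes n})\le e^{4\varepsilon^2}-1$, which gives in the same way an error of at least $\varepsilon n^{-1/2}/4$. Take the larger of the two errors, and use \eqref{eq:Lambda} together with $\tau_n^2\le n^{-1/2}$. This proves (ii). \qed

\subsection{Proof of Theorem~\ref{thm:algo}}

\emph{Proof of (i).}
Write $R_m=R_m(f)$. The assumption implies that $\sum_{l<m}R_l=o(\sqrt m/\log m)$. We can therefore choose $\delta=\delta_n\ge(\log n)^{-2}$ such that $\delta\log n\to0$ and
\[
R_m\le\delta/\sqrt m,\qquad\sum_{l=0}^{m-1}R_l\le\delta\sqrt m\qquad(n\le m\le n^2).
\]

Fix the covariates and such an $m$. Let $\mathbb P$ be the law of $m$ independent pairs, with covariates drawn uniformly from $W_1,\dots,W_n$ and labels drawn according to $f$. Let $\mathbb Q$ be the law of the first $m$ pairs when $\bbA$ is trained on its own predictions. For $q\in[c,1-c]$, the Kullback--Leibler divergence between the Bernoulli laws with parameters $p$ and $q$ is at most $(p-q)^2/c^2$. The chain rule, used as in \cite{YB}, gives
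\[
\KL(\mathbb P,\mathbb Q)\le c^{-2}\sum_{l=0}^{m-1}R_l\le c^{-2}\delta\sqrt m.
\]
Let $E_m\equiv\{g:\|g-f\|^2\le2\delta/\sqrt m\}$. By Markov's inequality, $\mathbb P(\hat f_m\in E_m)\ge1/2$. For any event $E$, the data processing inequality gives $\KL(\mathbb P,\mathbb Q)\ge\mathbb P(E)\log(1/\mathbb Q(E))-\log2$. Hence
\[
\Pi(E_m)\ge n^{-2}\,\Pi_m(E_m)\ge(4n^2)^{-1}\exp\big(-2c^{-2}\delta\sqrt m\big).
\]

Let $s(m)^2\equiv12c^{-2}\delta\sqrt m/n$. For large $n$, $s(m)\in[3\tau_n,1]$. The expected number of draws in the class of index $1/s(m)$ that fall in $E_m$ is then at least $\exp(c^{-2}\delta\sqrt m)/(16n^2)\ge n$. So, with probability at least $1-n^2e^{-n}$, there is such a draw for every $m\in[n,n^2]$.

The maps $g\mapsto c/g$ and $g\mapsto c/(1-g)$ are Lipschitz on $[c,1-c]$. On the above event, the class of index $1/s(m)$ thus approximates the relevant component within $C\sqrt\delta\,m^{-1/4}$. Taking $m=n$ gives $\rho\lesssim\sqrt\delta\,n^{-1/4}$.

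Now use the chain given by $m_j\equiv2^jn$, $1\le j\le J\equiv\lfloor\log_2n\rfloor$. Each term $s(m_j)r_{j-1}$ is at most $C\delta/\sqrt n$, and $r_J\lesssim\sqrt{\delta/n}$. In both arms,
\[
\Gamma_n\le\Gamma(1)\lesssim\frac{\delta\log n+\sqrt\delta}{\sqrt n}=o(n^{-1/2}).
\]
The smallest classes contain $e_1,\dots,e_n$, so $\rho_Q\vee\rho_G=o_P(1)$ as in Lemma~\ref{lem:complete}. Theorem~\ref{thm:main} yields \eqref{eq:ate}.

Under the weaker assumption, the same argument applies with $\delta=C_L/\log n$, where $C_L$ depends only on $L$. It gives $\Gamma_n=O(n^{-1/2})$ with probability at least $1-n^2e^{-n}$, uniformly in $P_0$. Theorem~\ref{thm:main} and the boundedness of $D^*(P_0)$ conclude.

\medskip\noindent\emph{Proof of (ii).}
Let $\ell\equiv(\log n)^{-\zeta}$. Use the construction of Section~\ref{app:lower} with $\alpha_Q\equiv1$ and $\alpha_G(s)\equiv1\wedge\ell/((s\wedge1)\sqrt n)$ for $s\ge\tau_n$. For large $n$, we have $\rho_Q=1$ and $\rho_G=\sqrt\ell\,n^{-1/4}$, so
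\[
\xA\ge\int_{\rho_G}^1\frac{\ell}{s\sqrt n}\,ds\ge\frac{(\log n)^{1-\zeta}}{4\sqrt n}.
\]
Theorem~\ref{thm:lower} gives the lower bound. It remains to exhibit the algorithm.

For $m\le n$, it returns the constant $1/2$. Since $|\pi-1/2|\le\sum_jb_j\le\varepsilon\rho_G$, its risk is at most $\ell/\sqrt n\le m^{-1/2}(\log m)^{-\zeta}$ for $2\le m\le n$.

For $m>n$, let $s^2\equiv1\wedge(\ell\sqrt m/n)$. The algorithm performs least squares over the functions $(1+g_k)/2$ with the terms $t_j>s$ deleted. For a finite class $\xF$ of $[0,1]$-valued functions and any $\nu$, the risk of least squares is at most
\[
2\min_{g\in\xF}\int(g-\pi)^2\,d\nu+C\,\frac{1+\log\mathrm{card}(\xF)}m
\]
\cite[Theorem~7.1]{GKKW}. Here $\log\mathrm{card}(\xF)\le ns^2$. The approximation error in supremum norm is at most $\alpha_G(s)$, and is zero if $s=1$. Hence $R_m(\pi)\lesssim(\ell/\sqrt m)\wedge(n/m)$. Using the first bound for $m\le n^3$ and the second for $m>n^3$ gives $R_m(\pi)\lesssim m^{-1/2}(\log m)^{-\zeta}$.

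\medskip\noindent\emph{Proof of (iii).}
Use the same construction with $\alpha_Q\equiv1$ and $\alpha_G\equiv n^{-\beta}$ on $[\tau_n,\infty)$. For large $n$, $\xA\ge n^{-\beta}/2$, so $\Lambda\gtrsim n^{-\beta}$ by \eqref{eq:Lambda}. Also, $|\pi-1/2|\le\varepsilon n^{-\beta}$.

Adjoin the indices $k$ to the covariate space as new points. Modify $P_k$ so that, with probability $1/(10n)$, $W$ equals the point $k$ and $A,Y$ are independent fair coins. This leaves $\Theta(P_k)=0$, and moves $P_k^{\otimes n}$ by at most $1/10$ in total variation. Le Cam's bound now gives an error of at least $\Lambda/4$ with probability at least $(1-1/3-1/10)/2>1/4$.

The algorithm returns the propensity score of $P_k$ if the point $k$ occurs in its sample, and $1/2$ if no such point occurs. Its risk is zero under $P_*$. Under the modified $P_k$, it is at most
\[
\varepsilon^2n^{-2\beta}e^{-m/(10n)}\le\varepsilon^2n^{-2\beta}(10n/m)^{2\beta}\le m^{-2\beta}.
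\]
This completes the proof. \qed

\end{document}
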